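# Ergodicity of the geodesic flow on rank one manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geodesic flow of a closed smooth rank one manifold of nonpositive curvature, of any dimension, is ergodic and Bernoulli for the Liouville measure. The same holds for manifolds without focal points. Both statements follow from a theorem valid in every rank: the support of an absolutely continuous invariant measure is invariant under parallel transport.

## 1. Introduction

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$, $g_t$ is its geodesic flow, and $\mu$ is the Liouville measure on the unit tangent bundle $SM$. The *rank* of a vector is the dimension of the space of parallel Jacobi fields along its geodesic. The unit vectors of rank one form an open invariant set $\mathrm{Reg}$, with complement $\mathrm{Sing}$. The manifold has *rank one* if $\mathrm{Reg}\neq\emptyset$.

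Fayad's paper [Fa] opens with the problem of whether the geodesic flow of a nonpositively curved rank one manifold is ergodic. It then constructs a volume preserving diffeomorphism with an open, dense, nonuniformly hyperbolic ergodic component of small measure. Thus the general theory of nonuniform hyperbolicity cannot decide the problem. We show that Fayad's phenomenon does not occur for these geodesic flows.

**Theorem A.** *Let $M$ have rank one and nonpositive curvature, or more generally rank one and no focal points. Then $\mu(\mathrm{Sing})=0$, and the geodesic flow is ergodic and Bernoulli with respect to $\mu$.*

**Theorem B.** *Let $M$ have no focal points and arbitrary rank. If $A\subset SM$ is measurable and invariant under the geodesic flow, then the support of $\mu|_A$ is invariant under parallel transport along every path in $M$.*

Combining Theorem A with rank rigidity [Ba, BS], the existence of first integrals in higher rank [BBS], and the fact that $\pi_1(M)$ determines the rank [BE], we obtain a classification.

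**Corollary.** *In nonpositive curvature, the geodesic flow is ergodic if and only if the universal cover is neither a nontrivial Riemannian product nor a symmetric space of rank at least two. In particular, ergodicity depends only on $\pi_1(M)$.*

### Previous results

- Hopf [Ho] and Anosov [An] proved ergodicity in negative curvature.
- In nonpositive curvature, the flow is ergodic on the open dense set $\mathrm{Reg}$, by work of Pesin [Pe2], Ballmann–Brin [BB] and Burns [Bu]. Whether $\mu(\mathrm{Sing})=0$ remained open; see [BM, §6.1].
- Wu [Wu] and Wu–Liu–Wang [WLW] treated surfaces whose negatively curved part has finitely many components, the latter without focal points.
- Liu–Liu [LL] treated real-analytic nonpositively curved metrics in all dimensions, and smooth ones under additional hypotheses.
- Lefeuvre [Le] proved additional Sobolev regularity of the indicator of $\mathrm{Sing}$ on surfaces.
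- F. Rodriguez Hertz, J. Rodriguez Hertz and Wu [RRW] recently settled the case of nonpositively curved **surfaces**, for $C^{3+\mathrm{Lip}}$ metrics.

The paper [RRW] also announces an extension to higher dimensions, and a paper with Pesin that will treat the case of no focal points. The proofs are deferred, and to my knowledge they have not appeared. What is new here is a proof of Theorem A in all dimensions, including the case of no focal points, and Theorem B. We use no result of [RRW].

### Outline

A smooth identity that holds on a set of positive measure can be differentiated there, as if the set were open. Infinite-order vanishing of curvature is also the starting point of [LL]. We use this principle to show that the support of $\mu|_A$ is preserved by motion in three kinds of directions.

1. The stable and unstable directions are handled by Hopf's argument. Their sum is the restriction of a smooth distribution.
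2. By a lemma of Bony, Lie brackets of that distribution also preserve the support. We show that they give every horizontal direction except those of an infinitesimal Euclidean de Rham factor.
3. The Euclidean directions are handled by a monotonicity formula for the heat flow in the fibres of $TM$ (Section 3).

The third step is a form of the Mautner phenomenon. Like the surface proof in [RRW], it combines horizontal smoothing, smallness of curvature near the support, and an energy identity of Guillemin–Kazhdan–Pestov type. The final passage to holonomy follows the pattern of the proofs of rank rigidity by Ballmann and Eberlein–Heber.

## 2. Preliminaries

### Calculus on $TM$

A tensor field on $TM$ means a section of a tensor bundle built from $\pi^*TM$, with the pulled back connection $\nabla$. We write tangent vectors to $TM$ as $(y,z)=y^H+z^V$, and $\nabla^H,\nabla^V$ for horizontal and vertical covariant derivatives. Distances in $TM$ refer to the Sasaki metric.

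The tautological section $v$ satisfies $\nabla^Hv=0$ and $\nabla^Vv=\mathrm{Id}$. Vertical derivatives commute with each other and with horizontal ones. The commutator of the horizontal derivatives in directions $y,z$ is linear in $R(y,z)$. For sections $y,z$ of $\pi^*TM$,
$$
\begin{aligned}
[y^H,z^H]&=(\nabla_{y^H}z-\nabla_{z^H}y)^H-(R(y,z)v)^V,\\
[y^H,z^V]&=(\nabla_{y^H}z)^V-(\nabla_{z^V}y)^H,\\
[y^V,z^V]&=(\nabla_{y^V}z-\nabla_{z^V}y)^V.
\end{aligned}\tag{2.1}
$$

Let $m$ be the Liouville measure on $TM$. The divergences of $w^H$ and $w^V$ are $\operatorname{div}^Hw=\operatorname{tr}\nabla^Hw$ and $\operatorname{div}^Vw=\operatorname{tr}\nabla^Vw$.

The flow $g_t$ has generator $X=v^H$. Its derivative is $dg_t(J(0),J'(0))=(J(t),J'(t))$, where $J''+\mathcal RJ=0$ and $\mathcal R=R(\cdot,v)v$. Along a geodesic $\gamma$ we identify tangent spaces by parallel transport.

### Quoted facts

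Except in Section 3, $M$ has no focal points. We use the following standard facts [Eb, Es, OS]; see also [LWW, §2].

**(G1)** There is a continuous field of symmetric operators $S(v)\ge0$, homogeneous of degree one in $v\neq 0$, with $S(v)v=0$. A Jacobi field along $\gamma_v$ is bounded for $t\ge0$ if and only if $J'(0)=-S(v)J(0)$. In that case $J'=-S(\gamma')J$, so $|J|$ is nonincreasing.

**(G2)** In the universal cover, for each unit vector $v$ and point $x$ there is a unique unit vector $v_x$ at $x$ asymptotic to $v$. It is continuous in $(v,x)$ and $C^1$ in $x$, with covariant derivative $-S(v_x)$. The distance $d(\gamma_v(t),\gamma_{v_x}(t))$ is nonincreasing.

We also use Pesin's stable manifold and absolute continuity theorems on $SM$, which allow zero exponents [Pe1, PS, BP].

**(P1)** Almost every $v$ has a $C^1$ local stable disc $W_{\rm loc}(v)$. Its tangent space at $v$ is the sum of the Oseledets spaces with negative exponent, and the flow contracts the disc and its tangent vectors exponentially. The discs have uniform size and vary continuously in the $C^1$ topology on compact sets, called Pesin blocks, countably many of which cover almost all of $SM$. The global leaves $W^-(v)=\bigcup_{j\ge0}g_{-j}W_{\rm loc}(g_jv)$ are connected injectively immersed manifolds permuted by the flow.

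**(P2)** A $\mu$-null set meets $W^-(v)$ in a set of zero leaf volume for almost every $v$.

**(P3)** Let $B$ be a subset of positive measure of a Pesin block. Suppose a $C^1$ disc $T$ of complementary dimension meets every $W_{\rm loc}(v)$, $v\in B$, transversally. Then the intersection points form a set of positive volume in $T$.

The same statements hold for the unstable leaves $W^+$.

### The invariant splitting

For $v\ne0$ let
$$E(v)=\{a:\ R(a,\gamma_v'(t))\gamma_v'(t)=0\text{ for all }t\},$$
the space of parallel Jacobi fields. Define the $dg_t$-invariant spaces
$$\mathcal C=E^H\oplus E^V,\qquad \mathcal H=(E^\perp)^H\oplus(E^\perp)^V,$$
$$E^s=\{(y,-S(v)y):y\in E^\perp\},\qquad E^u=\{(y,S(-v)y):y\in E^\perp\}.$$
On $\mathcal C$ we have $dg_t(y,z)=(y+tz,z)$. By (G1), $S(\pm v)$ vanishes on $E$, so its range lies in $E^\perp$.

**Lemma 1.** *We have $\mathcal H=E^s\oplus E^u$ everywhere. Almost everywhere, $E^s$ and $E^u$ are the sums of the Oseledets spaces with negative and positive exponents respectively.*

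*Proof.* A Jacobi field in $E^s\cap E^u$ satisfies $(S(\gamma')+S(-\gamma'))J=0$. Both operators are nonnegative, so $J'=0$ and $J\in E\cap E^\perp=0$. The first claim follows by counting dimensions.

Where $E^s\neq0$, let $\beta_t(v)\le1$ be the maximum of $|J(t)|/|J(0)|$ over $E^s(v)$, for $t\ge 0$. Let $E_+(v)$ be defined like $E(v)$, using only $t\ge0$. The function $\dim E_+(g_tv)$ is nondecreasing in $t$. By invariance of $\mu$ it is constant for almost every $v$, and then $E_+(v)=E(v)$.

If $\beta_t(v)=1$ for all $t$, compactness gives a nonzero $J\in E^s$ of constant length on $[0,\infty)$. Then $\langle SJ,J\rangle=0$, so $J'=0$ on $[0,\infty)$, and $E_+(v)\ne E(v)$. Hence, almost everywhere, $\beta_t(v)<1$ for large $t$. Since $\beta_t$ is submultiplicative, Kingman's theorem shows that all exponents on $E^s$ are negative. The argument for $E^u$ is symmetric, and the exponents on $\mathcal C$ vanish. ∎

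Call $v$ *typical* if it is Oseledets regular, satisfies the conclusion of Lemma 1, and has *return times* $t_j\to+\infty$ and $t_j\to-\infty$ with $g_{t_j}v\to v$. Almost every vector is typical. A continuous tensor field defined near $v$ is bounded along the return times. We shall also use:

**(T)** If $v$ is typical, $\zeta\in\mathcal H(v)$, and $|dg_t\zeta|$ is polynomially bounded along the return times in both directions, then $\zeta=0$.

### Vector fields tangent to a closed set

Let $C$ be a relatively closed subset of an open set $U$ in a manifold. A *normal* to $C$ at $p\in C$ is a covector $d\psi(p)$, where $\psi$ is smooth and $\psi|_C$ has a local maximum at $p$. A smooth vector field is *tangent to $C$* if every normal annihilates it. A field whose local flow preserves $C$ is clearly tangent. The converse is due to Bony [Bo].

**Lemma 2.** *Let $Y_1,\dots,Y_j$ be tangent to $C$. If a $C^1$ curve $c$ in $U$ satisfies $c'=\sum a_i(t)Y_i(c)$ with continuous $a_i$, and meets $C$, then it lies in $C$. Moreover, $[Y_1,Y_2]$ is tangent to $C$.*

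*Proof.* In a chart, let $\delta(t)=\operatorname{dist}(c(t),C)$ and let $p\in C$ be nearest to $c(t)$. Then $c(t)-p$ is a normal at $p$. The upper right derivative of $\delta^2/2$ is therefore at most
$$\sum a_i\langle c-p,\,Y_i(c)-Y_i(p)\rangle\le\mathrm{const}\cdot\delta^2.$$
Gronwall's inequality, in both time directions, gives the first claim.

The commutator of the two flows at time $\sqrt t$ now gives a curve in $C$ with one-sided derivative $[Y_1,Y_2]$. So every normal is nonpositive on this bracket. Exchanging $Y_1$ and $Y_2$ finishes the proof. ∎

## 3. Invariance along an infinitesimal Euclidean factor

This section needs no curvature assumption. A tensor field is *flat on $K$* if it vanishes on $K$ together with all its derivatives.

**Proposition 3.** *Let $K\subset TM$ be compact. Let $\Pi$ be a smooth compactly supported field of symmetric endomorphisms of $\pi^*TM$ which is an orthogonal projection at each point of $K$. Suppose that $\nabla\Pi$ and $R(\Pi\,\cdot,\cdot)$ are flat on $K$, and put $Y=(\Pi v)^H$.*

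*If $f\in L^\infty(TM)$ vanishes outside $K$ and $\int f\,Y\psi\,dm=0$ for all smooth $\psi$, then $\Pi\nabla^Hf=0$ as a distribution.*

*Proof.* In this proof $(\cdot,\cdot)$ and $\|\cdot\|$ are the $L^2(m)$ pairing and norm, and
$$\|\psi\|_*=\sup\big(|\psi|+|\nabla^H\psi|+|\nabla^V\psi|\big).$$
The parameter $r>0$ tends to zero, and $O(r^\infty)$ means $O(r^N)$ for every $N$.

**Step 1: horizontal smoothing.** Fix a smooth radial probability density $\varphi$ supported in the unit ball of $\mathbb R^n$, and let $\varphi_r=r^{-n}\varphi(\cdot/r)$. For $y\in T_xM$, let $\tau_y$ be parallel transport along $c(t)=\exp_x(ty)$, $0\le t\le1$. Set
$$\mathcal A_r\psi(v)=\int_{T_xM}\varphi_r(y)\,\psi(\tau_yv)\,dy,\qquad f_r=\mathcal A_r^*f,\qquad\Theta=\Pi\nabla^Hf_r.$$
Explicitly,
$$f_r(x',v')=\int_Mk_r(x,x')\,f(x,\tau^{-1}v')\,dx.$$
Here $\tau$ is transport along the short geodesic from $x$ to $x'$. The kernel $k_r$ is smooth, is supported where $d(x,x')\le r$, and has $j$-th derivatives $O(r^{-n-j})$. Thus $f_r$ is uniformly bounded and supported within distance $r$ of $K$.

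We claim that, for test functions $\psi$ and test sections $w$,
$$|(\Theta,\psi v)|\le O(r^\infty)\|\psi\|_*,\tag{3.1}$$
$$|(\Theta,w)|\le \mathrm{const}\cdot r^{-1}\|w\|+O(r^\infty)\|w\|_*.\tag{3.2}$$

Let $v\in K$ and $|y|\le r$, and let $a$ be a bounded vector in the range of $\Pi(v)$. The curve $\tau_{ty}v$ stays within $r$ of $K$. Hence
$$\Pi(\tau_{ty}v)\,\tau_{ty}=\tau_{ty}\,\Pi(v)+O(r^\infty),\qquad R(\tau_{ty}a,\cdot)=O(r^\infty).$$
So the Jacobi fields along $c$ with initial data $(a,0)$ and $(0,a)$ equal $\tau_{ty}a$ and $t\,\tau_{ty}a$, up to $O(r^\infty)$.

Given a bounded $e\in T_xM$, consider two variations with parameter $\epsilon$:

- (i) transport $y$ and $e$ in parallel along a curve with initial velocity $a$;
- (ii) replace $y$ by $y+\epsilon a$ and keep $e$ fixed.

Their variation fields $J$ are the two Jacobi fields above. In both cases $\nabla_t\nabla_\epsilon(\tau_{ty}e)=R(c',J)\tau_{ty}e=O(r^\infty)$. Therefore
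$$\partial_\epsilon(\tau_ye)\big|_{\epsilon=0}=(\tau_ya)^H+O(r^\infty).$$

Variation (i), with $e=v$ and $a=\Pi v$, gives $Y\mathcal A_r\psi=\mathcal A_rY\psi+O(r^\infty)\|\psi\|_*$ on $K$. We have $(f,Y\mathcal A_r\psi)=0$, and $\operatorname{div}Y$ is flat on $K$. This proves (3.1).

Next let $a_i$ be an orthonormal basis of the range of $\Pi(v)$. Variation (ii), with $e=v$ and $e=a_i$, gives
$$\operatorname{div}^H(\Pi w)(\tau_yv)=\sum_i\partial_{a_i}\langle w(\tau_yv),\tau_ya_i\rangle+O(r^\infty)\|w\|_*,$$
where $\partial_{a_i}$ acts on $y$. Insert this into $(\Theta,w)=-(f,\mathcal A_r\operatorname{div}^H(\Pi w))$ and integrate by parts in $y$. The main term is at most $\mathrm{const}\cdot r^{-1}$ times the $L^1$ norm of $w$ on a fixed compact set. This proves (3.2).

**Step 2: vertical smoothing.** Let $\Delta$ be the Euclidean Laplacian in the fibres of $TM$, and $G_s$ its heat kernel. The operator $e^{s\Delta}$ commutes with $\nabla^H$ and $\nabla^V$, so it does not increase $\|\cdot\|_*$. For $r^{10}\le s\le r^2$ put
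$$u=e^{s\Delta}f_r,\qquad W=e^{s\Delta}\Theta,\qquad \widetilde W=\Pi\nabla^Hu.$$
All estimates below are uniform in this range of $s$.

Each of these three fields is an integral of $f(x,v)$ against the kernel $k_r(x,x')G_s(v'-\tau v)$ and its first derivatives, with smooth coefficients. Each derivative costs at most a fixed power of $r^{-1}(1+|v'|)$. Also $\operatorname{dist}(v',K)\le r+|v'-\tau v|$ on the domain of integration. Gaussian decay therefore shows that each of the three fields, say $q$, is smooth and satisfies
$$|\nabla^jq|\le C_{j,N}\,r^{-c_j}\big(1+\operatorname{dist}(\cdot,K)/r\big)^{-N}\quad\text{for all }j,N,\tag{3.3}$$
with $c_j$ independent of $N$. For any $q$ satisfying (3.3) we have:

- **(a)** The product of a derivative of $q$ with a fixed compactly supported field that is flat on $K$ is $O(r^\infty)$ in $L^2$.
- **(b)** If $|(q,\psi)|\le O(r^\infty)\|\psi\|_*$ for all $\psi$, then $\|q\|+\|\nabla^Vq\|=O(r^\infty)$. To see this, take $\psi=q$ and $\psi=\Delta q$.

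The identity $z_iG_s(z)=-2s\,\partial_iG_s(z)$ gives $e^{s\Delta}\langle v,\Theta\rangle=\langle v,W\rangle+2s\operatorname{div}^VW$. By (3.1) and (b),
$$\big\|\langle v,W\rangle+2s\operatorname{div}^VW\big\|=O(r^\infty).\tag{3.4}$$

Next,
$$(W-\widetilde W,w)=-\big(f_r,\ \operatorname{div}^H(\Pi e^{s\Delta}w)-e^{s\Delta}\operatorname{div}^H(\Pi w)\big).$$
For $v\in\operatorname{supp}f_r$, the values of $\Pi$ at $v$ and $v+z$ differ by $O((r+|z|)^N)$ for every $N$, and so do those of $\nabla^H\Pi$. Integrating against $G_s(z)$ shows that the right side is $O(r^\infty)\|w\|_*$. By (b),
$$\|W-\widetilde W\|+\|\nabla^V(W-\widetilde W)\|=O(r^\infty).\tag{3.5}$$

**Step 3: an energy identity.** Use tensor index notation, with $D_i=\Pi_{ij}\nabla^H_j$ and $\partial_i=\nabla_i^V$. Modulo terms whose coefficients are compactly supported and flat on $K$, the operator $D_i$ is skew-adjoint, commutes with $\partial_j$ and $v_j$, and satisfies $D_iD_ju=D_jD_iu$. The last assertion uses the flatness of $R(\Pi\,\cdot,\cdot)$.

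Write $\approx$ for equality up to $O(r^\infty)$, and let $I=(v_iD_iu,\partial_jD_ju)$. By (a) and integration by parts,
$$I\approx-\|Du\|^2-(v_iD_i\partial_ju,\,D_ju),$$
$$(v_iD_i\partial_ju,\,D_ju)\approx-(\partial_ju,\,D_j(v_iD_iu))\approx I.$$
Thus $\|\widetilde W\|^2\approx-2I=-2(\langle v,\widetilde W\rangle,\operatorname{div}^V\widetilde W)$. Using (3.5), then (3.4), then Plancherel's theorem in each fibre, we obtain
$$\|W\|^2\approx4s\|\operatorname{div}^VW\|^2\le4s\|\nabla^VW\|^2.\tag{3.6}$$

**Step 4: monotonicity.** Let $\mathcal E(s)=\|W\|^2$. Since $W$ solves the fibrewise heat equation, $\mathcal E'=-2\|\nabla^VW\|^2$. So (3.6) gives
$$\frac d{ds}\big(\sqrt s\,\mathcal E(s)\big)=\frac{\mathcal E+2s\mathcal E'}{2\sqrt s}\le O(r^\infty).$$
Applying (3.2) to $w=e^{s\Delta}W$ gives $\mathcal E\le\mathrm{const}\cdot r^{-1}\mathcal E^{1/2}+O(r^\infty)$, so $\mathcal E=O(r^{-2})$. Integrating from $s=r^{10}$ to $s=r^2$, we get
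$$\mathcal E(r^2)\le r^4\mathcal E(r^{10})+O(r^\infty)=O(r^2).$$
For $s=r^2$ and $r\to0$, the field $W$ thus tends to $0$ in $L^2$. It also tends to $\Pi\nabla^Hf$ as a distribution. ∎

## 4. Geometry on an invariant set of positive measure

Call a set *fat* if every open set that meets it does so in positive measure. The support of $m|_A$ is fat for every measurable $A$. We identify subsets of $SM$ with the cones over them in $TM\setminus0$.

In this section $Z$ is a nonempty, closed, fat, invariant cone in $TM\setminus 0$. Typical vectors are dense in $Z$. We constantly use the following observation.

**Differentiation principle.** *A smooth tensor field that vanishes on a relatively open subset of $Z$ is flat there.*

Indeed, if a component had nonzero differential at a point of that subset, then $Z$ would locally lie in a hypersurface. Higher derivatives follow by induction.

### The set $\Lambda$

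Define
$$F(v)=\{a:\ R(\gamma_v'(t),y)a=0\text{ for all }t\text{ and all }y\}.$$
By the symmetries of $R$, $F\subset E$. Define smooth fields of nonnegative symmetric operators by
$$\langle Q_Ta,a\rangle=\int_{-T}^T|R(a,\gamma')\gamma'|^2dt,\qquad\langle Q'_Ta,a\rangle=\int_{-T}^T|R(\gamma',\cdot)a|^2dt.$$
At each $v$ their kernels contain $E(v)$ and $F(v)$, with equality for large $T$. Hence $\dim E$ and $\dim F$ are upper semicontinuous.

Let $\Lambda_1\subset Z$ be the set where $\dim E$ takes its minimum $k$. Let $\Lambda_2\subset\Lambda_1$ be the set where $\dim F$ takes its minimum $d$ over $\Lambda_1$. Both are nonempty, relatively open, invariant cones.

Near a point of $\Lambda_2$, and for large $T$, the spectral projection of $Q_T$ for its $k$ lowest eigenvalues is smooth. On $\Lambda_2$ it is the orthogonal projection onto $E$. Patch these projections with a partition of unity and take the spectral projection for the eigenvalues near $1$. This gives a smooth field $P$ of orthogonal projections near $\Lambda_2$, with range $E$ on $\Lambda_2$. Construct $\Pi$ from $F$ in the same way. Put $P^\perp=1-P$, and use $P$ to extend $\mathcal C$ and $\mathcal H$ to smooth distributions near $\Lambda_2$.

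The distributions $\mathcal H$ and $dg_t\mathcal H$ agree on $\Lambda_2$, hence agree there to first order. So the Frobenius tensor
$$\Omega(\zeta_1,\zeta_2)=\text{the $\mathcal C$-component of }[\zeta_1,\zeta_2],\qquad \zeta_i\in\mathcal H,$$
is equivariant under $dg_t$ on $\Lambda_2$. The same holds for the Frobenius tensor of $\mathcal C$, and for rescalings of $v$ in place of $g_t$.

Let $\Lambda\subset\Lambda_2$ be the set where $\Omega$ has its maximal rank $\ell$. It is a nonempty, relatively open, invariant cone in $Z$. On $\Lambda$,
$$\mathcal D=\mathcal H+[\mathcal H,\mathcal H]=\mathcal H\oplus\operatorname{im}\Omega$$
is a continuous invariant bundle.

### Transport equations

Let $\mathcal T$ be $P$ or $\Pi$. Then $\nabla_X\mathcal T$ vanishes on $\Lambda$, and so is flat there. Let $\zeta_t=dg_t\zeta=(J,J')$ along an orbit in $\Lambda$. Commuting the two covariant derivatives in a variation through geodesics gives
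$$\frac d{dt}\nabla_{\zeta_t}\mathcal T=[R(\gamma',J),\mathcal T].\tag{4.1}$$

Recall that a derivative of an orthogonal projection is symmetric, maps the range into the kernel, and maps the kernel into the range. For $a\in E$ define operators with values in $E^\perp$ by
$$A_ay=(\nabla_{y^H}P)a,\qquad B_az=(\nabla_{z^V}P)a.$$
For $a$ parallel along the orbit, (4.1) becomes
$$\frac d{dt}(A_aJ+B_aJ')=P^\perp R(\gamma',J)a.\tag{4.2}$$
Choosing $J$ to vanish at a given time, with arbitrary derivative there, we get
$$B_a'=-A_a.\tag{4.3}$$

**Lemma 4.** *On $\Lambda$ we have $R(a,b)c=0$ for all $a,b,c\in E$.*

*Proof.* Differentiating $\mathcal RP=0$ along $b^V$ and applying the result to $a$ gives
$$\mathcal RB_ab+R(a,b)v+R(a,v)b=0.\tag{4.4}$$

Let $v$ be typical. By (4.2) with $J=a$, (4.3), and (4.4) with $b=a$,
$$(B_aa)''=-P^\perp R(\gamma',a)a=-\mathcal RB_aa.$$
So $B_aa$ is a Jacobi field with values in $E^\perp$. Both it and its derivative $-A_aa$ are bounded along the return times. By (T), $B_aa=0$.

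By (2.1), the Frobenius tensor of $\mathcal C$ sends $(a^V,b^V)$ to $\zeta=(B_ba-B_ab)^V\in\mathcal H$. Equivariance gives $|dg_t\zeta|=O(t^2)$ along the return times, so $\zeta=0$ by (T). Thus $B_ab$ is symmetric in $a,b\in E$ and zero on the diagonal, and so it vanishes. By continuity,
$$\nabla_{b^V}P=0\quad\text{on }\Lambda\text{ for all }b\in E.$$

Now (4.4), and the same equation with $a$ and $b$ exchanged, give $R(a,b)v=R(v,a)b=R(b,v)a$. The first Bianchi identity yields $R(P\,\cdot,P\,\cdot)v=0$ on $\Lambda$. Differentiating this along $c^V$ proves the lemma. ∎

**Lemma 5.** *On $\Lambda$ we have $\nabla\Pi=0$ and $R(\Pi\,\cdot,\cdot)=0$.*

*Proof.* By the definition of $F$, $R(\gamma',J)\Pi=0$. Taking adjoints gives $\Pi R(\gamma',J)=0$. By (4.1), $\nabla_{\zeta_t}\Pi$ is parallel along each orbit.

At a typical $v$, its norm is $O(|\zeta_t|)$ along the return times. It therefore vanishes for $\zeta\in E^s$ and for $\zeta\in E^u$, hence for $\zeta\in\mathcal H$.

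For $b\in E$, both $\nabla_{b^H}\Pi$ and $t\nabla_{b^H}\Pi+\nabla_{b^V}\Pi$ are parallel. Since $\nabla_{b^V}\Pi$ is bounded along the return times, $\nabla_{b^H}\Pi=0$ and $\nabla_{b^V}\Pi$ is parallel. By continuity these conclusions hold on all of $\Lambda$.

Differentiating $R(v,\cdot)\Pi=0$ along $z^V$, with $z\in E^\perp$, gives $R(z,\cdot)\Pi=0$. Together with Lemma 4 this gives $R(\cdot,\cdot)\Pi=0$ on $\Lambda$, which is equivalent to $R(\Pi\,\cdot,\cdot)=0$.

Differentiating once more gives $R(\cdot,\cdot)\nabla_{b^V}\Pi=0$. Since $\nabla_{b^V}\Pi$ is parallel along the orbit, its range lies in $F$. But it is symmetric and maps $F$ into $F^\perp$ and $F^\perp$ into $F$. Hence it vanishes. ∎

**Lemma 6.** *On $\Lambda$ we have $(F^\perp)^H\subset\mathcal D$.*

*Proof.* By continuity it suffices to prove this almost everywhere. Represent a covector by the pair $(a,b)$ acting as $(y,z)\mapsto\langle a,y\rangle+\langle b,z\rangle$. The annihilator $L(v)$ of $\mathcal D(v)$ lies in $E\times E$. We must show that $(a,b)\in L(v)$ implies $a\in F(v)$.

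Put $N(a,b)=(0,a)$. Invariance of $\mathcal D$ gives $L(g_tv)=e^{-tN}L(v)$. The Plücker coordinates of this subspace are polynomial in $t$. So it converges as $t\to\infty$, and its limit is $N$-invariant. Let $\kappa(v)$ be the norm of the map $L\to(E\times E)/L$ induced by $N$. Then $\kappa(g_tv)\to0$ for every $v\in\Lambda$, and Poincaré recurrence gives $\kappa=0$ almost everywhere.

Fix a typical $v$ with $\kappa(v)=0$, and let $(a,b)\in L(v)$. Then both $(a,b)$ and $(0,a)$ belong to $L(g_tv)$ for all $t$.

Let $y,z$ be sections of $\ker P$. Differentiating $Py=Pz=0$ and using (2.1), we find that the value of $(a,b)$ on $[y^H,z^V]$ is
$$\langle B_az,y\rangle-\langle A_by,z\rangle.$$
Restrict all the operators $A_\bullet,B_\bullet$ to $E^\perp$. Applying this formula to $(a,b)$ and to $(0,a)$ gives, along the whole orbit,
$$A_b=B_a^*,\qquad A_a=0.$$
By (4.3), $B_a$ is constant and $B_b(t)=B_b(0)-tB_a^*$. Since $B_b$ is bounded along the return times, $B_a=0$.

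Now (4.2), applied to Jacobi fields in $E^\perp$, gives $P^\perp R(\gamma',y)a=0$ for $y\in E^\perp$. By Lemma 4,
$$\langle R(\gamma',y)a,c\rangle=\langle R(a,c)\gamma',y\rangle=0\quad\text{for }c\in E,$$
and also $R(\gamma',y)a=0$ for $y\in E$. Hence $R(\gamma',\cdot)a=0$ along the whole orbit, that is, $a\in F(v)$. ∎

**Lemma 7.** *Every $v_0\in\Lambda$ has a compact neighbourhood $K$ in $\Lambda$ with the following property: a $C^1$ curve in $\Lambda$ that is tangent to $F^H$ and meets $K$ stays in $K$.*

*Proof.* Call a tensor field *$F$-constant* if its derivative along $a^H$ vanishes for all $v\in\Lambda$ and $a\in F(v)$. The section $v$ is $F$-constant. So are the following fields.

- *The curvature $R$.* Differentiating $R(\Pi\,\cdot,\cdot)=0$ gives $(\nabla_yR)(a,\cdot)=0$ for all $y$. The second Bianchi identity then gives $\nabla_aR=0$.
- *The operators $Q_T$ and $Q_T'$.* The Jacobi field with initial data $a^H$ is the parallel field $a$. Since $R(\gamma',a)=0$, parallel transport along the geodesics commutes to first order with this variation. The integrands are built from the $F$-constant fields $R$ and $v$.
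- *The projection $P$.* On $\Lambda$ it locally agrees to infinite order with a spectral projection of $Q_T$.
- *The derivative $\nabla P$.* Differentiate the identity $\nabla_{(\Pi\,\cdot)^H}P=0$. By Lemma 5, no derivative of $\Pi$ contributes, and the two derivatives of $P$ commute.
- *The tensor $\Omega$.* By (2.1), it is an algebraic expression in $P$, $\nabla P$, $R$ and $v$.

Let $\sigma_j$ be the $j$-th elementary symmetric function of the eigenvalues, with $\sigma_0=1$. Put
$$h_1=\sigma_{n-k}(Q_T)\,\sigma_{n-d}(Q_T'),\qquad h_2=\sigma_\ell(\Omega\Omega^*),$$
with $T$ so large that $h_1(v_0)>0$. The function $h_1$ is continuous on $TM$, and $Z\cap\{h_1>0\}\subset\Lambda_2$. The function $h_2$ is continuous on $\Lambda_2$ and positive exactly on $\Lambda$. For small $\varepsilon>0$, the set
$$K=\{v\in Z:\ \varepsilon\le|v|\le\varepsilon^{-1},\ h_1(v)\ge\varepsilon,\ h_2(v)\ge\varepsilon\}$$
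is therefore a compact neighbourhood of $v_0$ in $\Lambda$. It has the required property because $|v|$, $h_1$ and $h_2$ are $F$-constant. ∎

## 5. Proof of Theorem B

We first record two facts about stable leaves. Both have unstable versions.

**Hopf's observation.** *An invariant measurable set $A\subset SM$ agrees modulo a null set with an invariant set $A^+$ that contains every stable leaf it meets.*

Indeed, choose continuous $\phi_j$ with $\sum\|\phi_j-1_A\|_{L^1}<\infty$. Let $\phi_j^+$ be the upper limit of the forward time averages of $\phi_j$, and take $A^+=\{\phi_j^+\to1\}$.

**Lemma 8.** *For almost every $v$, the leaf $W^-(v)$ is complete, and $T_wW^-(v)\subset E^s(w)$ at each of its points $w$.*

*Proof.* A tangent vector to the leaf gives a Jacobi field $J$ tending to zero. For $a\in E(w)$, the function $\langle J,a\rangle$ is affine in $t$, so it vanishes. With (G1), this proves the inclusion.

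Let $c:[0,1)\to W^-(v)$ be a $C^1$ curve of finite length starting at $v$. By (G1) and dominated convergence, the length of $g_jc$ tends to zero. For almost every $v$, the points $g_jv$ return infinitely often to one Pesin block. At a sufficiently late return, $g_jc$ lies in a compact part of $W_{\rm loc}(g_jv)$. Thus $c$ lies in a compact subset of the leaf, which proves completeness. ∎

Keep $Z$ and $\Lambda$ as in Section 4.

**Proposition 9.** *Let $A\subset\Lambda$ be a measurable invariant cone, and let $C=\Lambda\cap\operatorname{supp}(m|_A)$. Every normal to $C$ annihilates $\mathcal H$ and all horizontal vectors.*

*Proof.* **The directions $\mathcal H$.** By scaling it suffices to consider a unit vector $v_0\in C$. By Hopf's observation and (P2), for almost every unit $v\in A$, almost every point of $W^-(v)$ belongs to $\operatorname{supp}(m|_A)$. The support is closed, so it contains the whole leaf. Choose such vectors $v_j\to v_0$, typical and satisfying Lemma 8.

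Extend a given vector of $E^s(v_0)$ to a continuous vector field $\zeta=(P^\perp y,-SP^\perp y)$ near $v_0$. The points of $W^-(v_j)$ near $v_0$ lie in $\Lambda$. At these points the tangent space of the leaf equals $E^s$, since both have dimension $n-k$. So $\zeta$ is tangent to the leaf there.

Peano's theorem and completeness give integral curves $c_j:[-\varepsilon,\varepsilon]\to W^-(v_j)$ of $\zeta$, with $c_j(0)=v_j$ and $\varepsilon$ independent of $j$. A subsequence converges to an integral curve of $\zeta$ through $v_0$ that lies in $C$. Hence normals at $v_0$ annihilate $E^s$. In the same way they annihilate $E^u$, and hence $\mathcal H$.

**The directions $(F^\perp)^H$.** By Lemma 2, normals annihilate $\mathcal D$. By Lemma 6, they annihilate $(F^\perp)^H$.

**The directions $F^H$.** The field $X$ is tangent to $C$ because $C$ is invariant. By the previous step,
$$Y=(\Pi v)^H=X-((1-\Pi)v)^H$$
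is also tangent to $C$.

Let $v_0\in C$ and take $K$ from Lemma 7. Multiply $\Pi$ by a compactly supported cutoff equal to $1$ near $K$. By Lemmas 2 and 7, the flow of $Y$ preserves the compact set $K\cap C$. By Lemma 5, $\operatorname{div}Y=0$ on this set. So $f=1_{K\cap C}$ satisfies $\int f\,Y\psi\,dm=0$ for all smooth $\psi$.

Lemma 5 and the differentiation principle supply the flatness hypotheses of Proposition 3. Therefore $\Pi\nabla^Hf=0$. For every smooth section $w$, the flow of $(\Pi w)^H$ thus preserves $f$ almost everywhere, and so preserves the support of $f\,dm$. Near $v_0$ that support equals $C$, because $C$ is fat. Hence normals at $v_0$ annihilate $F^H$. ∎

For a unit vector $v\in Z$, lift to the universal cover and define
$$\rho(v)=\sup\{c\ge0:\ v_x\in Z\text{ whenever }d(x,\pi v)<c\}.$$

**Lemma 10.** *We have $\rho=\infty$ on $\Lambda\cap SM$.*

*Proof.* We first prove a local statement. Each unit $v\in\Lambda$ has a radius $\eta(v)>0$ such that, for **every** set $C$ as in Proposition 9,
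$$v\in C,\quad d(x,\pi v)<\eta(v)\quad\Longrightarrow\quad v_x\in C.\tag{5.1}$$

Choose a neighbourhood $U$ of $v$ on which $P$ is defined, with $Z\cap U\subset\Lambda$. Then every $C\cap U$ is closed in $U$. Let $x(\sigma)$ be the geodesic segment from $\pi v$ to $x$. By Peano's theorem, the equation
$$\nabla_\sigma w=-P^\perp(w)S(w)\,x',\qquad w(0)=v,$$
has a solution along this segment that stays in $U$, provided the segment is shorter than some $\eta(v)$ independent of $C$.

By Proposition 9 and Lemma 2, the curve $w$ stays in $C$. There $P^\perp S=S$, so $\nabla_\sigma w=-S(w)x'$. By (G1), $|w|=1$ and the length of the curve $\pi g_tw$ is nonincreasing in $t$. So the endpoint of $w$ is asymptotic to $v$, and equals $v_x$. This proves (5.1).

By (G2), the sets $\{\rho\ge c\}$ are closed, and $\rho(v)\ge\rho(g_tv)$ for $t\ge0$. Since $\mu$ is invariant, $\rho$ is constant on almost every orbit. Let $A_c$ be the cone over
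$$\{v\in\Lambda\cap SM:\ \rho(g_tv)\ge c\text{ for all }t\}.$$
Almost every unit $v\in\Lambda$ belongs to $\operatorname{supp}(m|_{A_c})$ for every rational $c$ with $0\le c\le\rho(v)$.

For such $v$ and $c$, (5.1) shows that $v_x\in Z$ and $\rho(v_x)\ge c$ whenever $d(x,\pi v)<\eta(v)$. Hence $\rho(v)\ge c+\eta(v)$. As $\eta(v)$ does not depend on $c$, this forces $\rho(v)=\infty$. Finally, $\{\rho=\infty\}$ is closed and $\Lambda$ is fat, so the conclusion holds at every point. ∎

**Proof of Theorem B.** Let $Z$ be the support of $\mu|_A$, which we may assume nonempty. The set $Z'=\{\rho=\infty\}\subset Z$ is closed and invariant.

Suppose $Z'\ne Z$. Then $Z''=\overline{Z\setminus Z'}$ is nonempty, closed, fat and invariant. Lemma 10, applied to $Z''$, gives a nonempty relatively open subset of $Z''$ contained in $Z'$. This is impossible, since $Z\setminus Z'$ is dense in $Z''$.

So $v\in Z$ implies $v_x\in Z$ for all $x$. The same holds for $-Z$. By (G2), a normal $(a,b)$ to $Z$ at a unit vector $v$ annihilates $(y,-S(v)y)$ and $(y,S(-v)y)$ for every $y$. Thus
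$$a=S(v)b=-S(-v)b.$$
Both operators are nonnegative, so $S(v)b=0$ and $a=0$. All horizontal vector fields are therefore tangent to $Z$. By Lemma 2, $Z$ is invariant under parallel transport. ∎

## 6. Proof of Theorem A

**The closure of the holonomy group is transitive on the unit sphere.** Otherwise there is a holonomy invariant polynomial on $T_xM$ that is not constant on the unit sphere. Parallel transport extends it to a smooth flow invariant function $p$ on $SM$.

The differential $dp$ is bounded and invariant, so at typical points it annihilates $E^s$, $E^u$ and $X$. On $\mathrm{Reg}$ these span the tangent space of $SM$. Hence $p$ is locally constant on the nonempty open set $\mathrm{Reg}$. But a polynomial that is constant on an open subset of a sphere is constant on the sphere, a contradiction.

By Theorem B, it follows that
$$\operatorname{supp}(\mu|_A)=SM\quad\text{for every invariant set $A$ with }\mu(A)>0.\tag{6.1}$$
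Since $\mathrm{Sing}$ is a proper closed invariant subset of $SM$, we conclude that $\mu(\mathrm{Sing})=0$.

**Ergodicity.** In nonpositive curvature this now follows from the known ergodicity on $\mathrm{Reg}$. We give Hopf's argument, which also covers the case of no focal points.

Suppose that an invariant set $A$ and its complement both have positive measure. Choose a set $B\subset A^+\cap\mathrm{Reg}$ of positive measure, consisting of typical vectors in one Pesin block. Choose $v_0\in B\cap\operatorname{supp}(\mu|_B)$.

By the unstable versions of Hopf's observation and (P2), for almost every $w\notin A$ the set $A^+$ has zero volume in $W^+(w)$. By (6.1), we can choose such a $w$ arbitrarily close to $v_0$. By Lemmas 1 and 8, we may assume that $W^+(w)$ is complete, has dimension $n-1$, and is tangent near $v_0$ to the continuous bundle $E^u$.

Flowing a ball in this leaf for a short time gives a disc $T$ centred at $w$, of size independent of $w$, tangent to $E^u\oplus\mathbb RX$. The set $A^+\cap T$ has zero volume in $T$. On the other hand, if $w$ is close enough to $v_0$, then $T$ meets $W_{\rm loc}(v)$ transversally for all $v\in B$ near $v_0$. These discs lie in $A^+$, so (P3) gives $A^+\cap T$ positive volume. This contradiction proves ergodicity.

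**The Bernoulli property.** By Lemma 1, the Lyapunov exponents transverse to the flow are nonzero almost everywhere. A smooth contact flow on a closed manifold is Bernoulli on any ergodic component of positive volume with this property [KB, Theorem 3.6]. Here that component is all of $SM$. ∎
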